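\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\def\bR{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Monge--Amp\`ere equations measurable in one direction]{The three-dimensional Monge--Amp\`ere equation with a right-hand side measurable in one direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35J96, 35B53, 35B65, 35R05}

\keywords{Monge--Amp\`ere equation, Liouville theorem, partial Schauder estimates, partially BMO data.}

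\begin{abstract}
A J\"orgens--Calabi--Pogorelov theorem is proved for the Monge--Amp\`ere equation in $\bR^3$ whose right-hand side is an arbitrary doubling measure in one variable $t$. It covers all measurable functions of $t$ lying between two positive constants. It also covers the powers $|t|^\alpha$, $\alpha>-1$, which Jin and Xiong treated in the plane. Interior $C^{1,1}$ estimates are obtained for right-hand sides that are measurable in $t$ and H\"older continuous in the other two variables. Interior $W^{2,p}$ estimates are obtained under a mean oscillation condition in which the rough direction may vary.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study convex Alexandrov solutions of
\begin{equation}\label{ma}
\det\nabla^2u=f(t,x),\qquad (t,x)\in\bR\times\bR^2.
\end{equation}
Here $\nabla$ is the gradient in all three variables, and $D$ will denote the gradient in the last two. No regularity of $f$ in $t$ is assumed, and its oscillation in $t$ need not be small.

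The first problem is to classify the entire solutions when $f=f(t)$. For $f\equiv1$ they are quadratic polynomials, by the theorem of J\"orgens, Calabi and Pogorelov; see \cite{Fi}. If $P''=f$, then $P(t)+|x|^2/2$ is a solution, and one asks whether the affine symmetries of the equation produce all the others. Jin and Xiong \cite{JX} proved this in the plane for $f=|t|^\alpha$, $\alpha>-1$. That equation is a blow-up limit in the work of Daskalopoulos and Savin \cite{DS} on the Weyl problem. The proof in \cite{JX} uses the partial Legendre transform, which linearizes the equation only in two dimensions.

The known theorems in higher dimensions need more structure. Caffarelli and Li \cite{CL} treat periodic data. Savin \cite{Sa14} and Jhaveri and Savin \cite{JS} treat power weights on a half space, with a Dirichlet or a Neumann condition. The monotonicity formula of Collins and Tong \cite{CT} applies to homogeneous densities and detects homogeneous solutions. As far as we know, the problem in the whole space was open in every dimension greater than two, both for $|t|^\alpha$ and for measurable $f(t)$ between two positive constants. Theorem \ref{thm1} solves it in $\bR^3$ for every doubling measure.

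The second problem is the local counterpart of the first. Caffarelli's $W^{2,p}$ and $C^{2,\sigma}$ estimates \cite{C90} require $f$ to have small oscillation, or to be H\"older continuous, in all variables. Huang \cite{Hu} allowed data of VMO type. If $f$ only lies between two positive constants, strictly convex solutions are in $W^{2,1+\eps}$ \cite{DF,DFS}, and Wang's examples \cite{Wa} show that $\eps$ must depend on these constants. For uniformly elliptic linear equations, on the other hand, roughness in one direction is harmless. See \cite{KK,Kr,DK} for $L_p$-estimates and \cite{DSK,TW} for partial Schauder estimates. The planar Monge--Amp\`ere equation under incomplete H\"older assumptions was studied by Li \cite{Li}. We show that in $\bR^3$ the $C^{1,1}$ and $W^{2,p}$ estimates need no regularity in one direction; see Theorems \ref{thm2} and \ref{thm3}.

The guiding idea comes from the work of Dong and Kim \cite{DK} on higher order systems. When the coefficients depend only on $t$, they differentiate the system tangentially. The highest $t$-derivative of the solution is discontinuous, so they estimate instead a combination $\Theta$ of derivatives that the system makes regular. General coefficients are then compared with layered ones at each scale. For \eqref{ma} the corresponding combination is
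\begin{equation}\label{theta}
\Theta:=\frac{u_{tt}-(D^2u)^{-1}Du_t\cdot Du_t}{f}=\frac1{\det D^2u}.
\end{equation}

The new difficulty is the lack of uniform ellipticity. When $f=f(t)$, Pogorelov's estimate bounds $D^2u$ from above. A bound from below is normally deduced from an estimate of $u_{tt}$, whose proof differentiates $f$ twice. Our substitute is Lemma \ref{key}: if $w$ is the partial Legendre transform of $u$ and $w_{11}<M$, then
$$
\big((M-w_{11})\Theta\big)^{1/3}
$$
is a supersolution of the linearized equation, whatever $f(t)$ is. We blow up at a point where $w_{11}$ is nearly maximal, at the scale on which $D^2w$ begins to oscillate. The supersolution forces $w_{11}$ to be constant in the limit. The limiting equation is then linear, and it admits no such oscillation.

Lemma \ref{key} uses that there are exactly two tangential variables. It was suggested by Andrews' maximum principles for parabolic equations in two space variables \cite{An99,An04}. We do not settle either problem in dimensions four and higher. The other tools are adapted from known arguments: Savin's small perturbation method \cite{Sa07}, Moser's logarithmic estimate, and the covering argument of \cite{C90,DFS}.

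The paper is arranged as follows. Section \ref{sec2} contains the statements, and Section \ref{sec3} collects facts on sections and on linear equations. Solutions close to a model are studied in Section \ref{sec4}. The main a priori estimate is derived in Section \ref{sec5}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec6} and \ref{sec7}, and the $W^{2,p}$ estimate in Section \ref{sec8}.

\section{Main results}\label{sec2}

We write $X=(t,x)$ and $Y=(t,y)$ for points of $\bR\times\bR^2$. Numerical subscripts on functions denote derivatives in the last two variables. Balls in $\bR^3$ and $\bR^2$ are denoted by $B_r$ and $B'_r$, and
$$
\Omega_d=\{X\in\Omega:\dist(X,\partial\Omega)>d\}.
$$
For symmetric matrices, $|A|$ is the operator norm, $\cof A$ is the cofactor matrix, and $A:A'=\tr(AA')$.

For $K,\nu\ge1$, let $\cD=\cD(K,\nu)$ be the set of nonzero Radon measures $\mu$ on $\bR$ such that
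\begin{equation}\label{doub}
\mu(J)\le K\big(|J|/|J'|\big)^\nu\mu(J')
\end{equation}
for all bounded open intervals $J'\subset J$. A nonzero measure is doubling if and only if it belongs to one of these classes. Let $P=P_\mu$ be defined by $P''=\mu$ and $P(0)=P'(0)=0$. The equation $\det\nabla^2u=f\mu$ means that the Monge--Amp\`ere measure of the convex function $u$ is $f(t,x)\,d\mu(t)\,dx$.

We begin with the result in the whole space.

\begin{theorem}\label{thm1}
Let $\mu$ be a nonzero doubling measure on $\bR$, and let $u$ be a convex solution of $\det\nabla^2u=\mu$ in $\bR^3$. Then, up to an affine function,
\begin{equation}\label{sol}
u(t,x)=\frac{P(t)}{\det A}+\frac12A(x+tb)\cdot(x+tb),
\end{equation}
where $b\in\bR^2$ and $A$ is a positive definite symmetric $2\times2$ matrix.
\end{theorem}

No growth condition is imposed on $u$. Conversely, every function \eqref{sol} is a solution. For the interior estimates we use the following condition, where $\sigma\in(0,1)$.

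\begin{assumption}[$\sigma$]\label{ass1}
The function $f$ is Borel measurable on $\bR^3$, $K^{-1}\le f\le K$, and
$$
|f(t,x)-f(t,x')|\le K|x-x'|^\sigma\quad\text{for all }t,x,x'.
$$
\end{assumption}

\begin{theorem}\label{thm2}
Let $\Omega$ be an open convex set with $B_{1/K}\subset\Omega\subset B_K$. Let $\mu\in\cD(K,\nu)$ with $K^{-1}\le\mu((-1,1))\le K$, and let $u\in C(\overline\Omega)$ be the convex solution of
\begin{equation}\label{dir}
\det\nabla^2u=f\mu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega.
\end{equation}
Under Assumption \ref{ass1} $(\sigma)$, for every $d>0$ there is $N=N(K,\nu,\sigma,d)$ with the following properties.

\noindent(i) $N^{-1}I\le D^2u\le NI$ in $\Omega_d$.

\noindent(ii) If $d\mu\le K\,dt$ on $(-K,K)$, then $|\nabla^2u|\le N$ in $\Omega_d$.

\noindent(iii) If $\mu$ is the Lebesgue measure, then $\|D\nabla u\|_{C^\sigma(\Omega_d)}\le N$.
\end{theorem}

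\begin{corollary}\label{ot}
Let $f$ and $g$ be probability densities on bounded open convex sets $\Omega,\Omega^*\subset\bR^3$. Suppose that $f$ is the restriction of a function satisfying Assumption \ref{ass1}, and that $g$ is H\"older continuous and bounded away from zero. Then the optimal transport map from $f$ to $g$ for the quadratic cost is locally bi-Lipschitz in $\Omega$.
\end{corollary}

\begin{remark}
The doubling condition cannot be dropped from Theorem \ref{thm1}. Indeed, the convex function $2e^{t/2}\cosh x_1+x_2^2/2$ solves $\det\nabla^2u=e^t$. In Theorem \ref{thm2} (iii), the quantity $\Theta$ is H\"older continuous, but $u_{tt}$ need not be continuous, as \eqref{sol} shows.
\end{remark}

\section{Some auxiliary estimates}\label{sec3}

Unless stated otherwise, $N$ and $c$ are positive constants depending on $K$ and $\nu$.

\subsection{Sections}
Measures in $\cD$ have full support and no atoms. The class $\cD$ is preserved by affine changes of variable, by multiplication by positive constants, and by mollification. The set
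$$
\cD_1=\{\mu\in\cD:\mu((-1,1))=1\}
$$
is compact for weak convergence, and $\mu_k\to\mu$ implies $P_{\mu_k}\to P_\mu$ locally uniformly. Let $P^{t_0}$ be $P$ minus its tangent line at $t_0$. For $\mu\in\cD_1$ and $s>0$, condition \eqref{doub} gives a positive lower bound for $P^{t_0}(t_0\pm s)$ in terms of $K$, $\nu$, $s$ and a bound for $|t_0|$.

If an ellipsoid $E$ projects onto the interval $J$ of the $t$-axis, its $d\mu\,dx$ measure is comparable to $|E|\mu(J)/|J|$. By John's lemma, $d\mu\,dx$ is therefore doubling on convex sets, and Caffarelli's theory applies to the sections
$$
S_h(X)=\{X':u(X')<u(X)+\nabla u(X)\cdot(X'-X)+h\}.
$$
The next lemma summarizes what we need from \cite{C91}; see also \cite[Chapter 3]{Gu}.

\begin{lemma}\label{caf}
Let $\det\nabla^2u=f\mu$ in $\Omega$, where $\mu\in\cD$ and $K^{-1}\le f\le K$. Suppose that either $\Omega=\bR^3$, or $\Omega$ is bounded and convex and $u=0$ on $\partial\Omega$. Then $u$ is strictly convex and $C^1$, and its sections are bounded.

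\noindent(i) There are $1/2<\tau_1<\tau_2<1$, depending on $K$ and $\nu$, such that the following holds. If $S_h(X)\Subset\Omega$ and $S_h=S_h(X)-X$, then
\begin{equation}\label{sec}
-cS_h\subset S_h,\qquad\tau_1S_h\subset S_{h/2}\subset\tau_2S_h,
\end{equation}
$$
ch^3\le|S_h|\int_{S_h(X)}d\mu\,dx\le Nh^3.
$$

\noindent(ii) Suppose that $B_{1/C}\subset\Omega\subset B_C$ and $C^{-1}\le\mu((-1,1))\le C$. For $X\in\overline{\Omega_d}$ and $h\le h_0$ we have $S_h(X)\Subset\Omega$ and
\begin{equation}\label{diam}
B_{h/N}(X)\subset S_h(X)\subset B_{Nh^\beta}(X).
\end{equation}
Here $\beta=\beta(K,\nu)\in(0,1)$, while $h_0$ and $N$ also depend on $C$ and $d$.
\end{lemma}

We call a solution \emph{layered} if $f\equiv1$. We call it \emph{smooth} if $d\mu=m(t)\,dt$ with $m>0$, and $m,f,u\in C^\infty$. If the right-hand side of \eqref{dir} is mollified, the corresponding solutions are smooth in $\Omega$ and converge to $u$ locally uniformly; see \cite{Fi,Gu}.

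By a \emph{normalized solution of height $R\ge1$} we mean a solution with $\mu\in\cD_1$, $K^{-1}\le f\le K$, $u(0)=0$ and $\nabla u(0)=0$, such that $S_R=S_R(0)$ is compactly contained in the domain and
$$
B_{1/N_0}\subset S_1\subset B_{N_0}.
$$
For a suitable $N_0(K,\nu)$, every section $S_h(X_0)\Subset\Omega$ can be normalized. Indeed, John's lemma and \eqref{sec} give a linear map $T$ such that $T(B_1)$ is comparable to $S_h(X_0)-X_0$. After composing with a rotation, $T(t,x)=(\lambda t,Lx+tb)$. Put
\begin{equation}\label{norm}
\tilde u(X)=h^{-1}\big(u(X_0+TX)-u(X_0)-\nabla u(X_0)\cdot TX\big).
\end{equation}
Then $\det\nabla^2\tilde u=f(X_0+TX)\tilde\mu$ with $\tilde\mu\in\cD$. By Lemma \ref{caf} (i), $\tilde\mu((-1,1))$ is comparable to $1$, and a bounded dilation in $x$ makes it equal to $1$. Note that $D^2\tilde u=h^{-1}L^{\mathsf T}D^2u\,L$.

\subsection{The partial Legendre transform}
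Set
$$
w(t,y)=\sup_x\big(x\cdot y-u(t,x)\big),\qquad\Psi(t,x)=(t,Du(t,x)).
$$
For a smooth solution, $\Psi$ is a diffeomorphism onto its image, and at corresponding points
\begin{equation}\label{leg}
Dw=x,\quad D^2w=(D^2u)^{-1},\quad Dw_t=-(D^2u)^{-1}Du_t.
\end{equation}
Also $w_{tt}=-\det\nabla^2u/\det D^2u$. Hence $\Theta=\det D^2w$ and
\begin{equation}\label{weq}
w_{tt}+F(t,y)\,m(t)\det D^2w=0,\qquad D^2w>0,
\end{equation}
where $F=f\circ\Psi^{-1}$. When $F\equiv1$, the weak form of \eqref{weq} is
\begin{equation}\label{weak}
\int w\varphi_{tt}\,dt\,dy+\int\Big(\int\varphi(t,\cdot)\det D^2w(t,\cdot)\Big)d\mu(t)=0,\quad\varphi\in C_0^\infty.
\end{equation}
The inner integral is taken against the Monge--Amp\`ere measure of $w(t,\cdot)$. If $w_k\to w$ locally uniformly, the inner integrals converge uniformly in $t$, by the weak continuity of this measure. Thus \eqref{weak} holds for locally uniform limits of solutions of \eqref{weq} with $m_k\,dt\to\mu$ and $F_k\to1$.

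\begin{lemma}\label{comp}
(i) For every compact $E\subset\bR^3$ there are $h$ and $N$, depending on $K,\nu,E$, such that every smooth normalized solution of height at least $2h$ satisfies $E\subset\Psi(S_h)$ and
\begin{equation}\label{hold}
|\Psi^{-1}(Y)-\Psi^{-1}(Y')|\le N|Y-Y'|^\beta,\quad Y,Y'\in E.
\end{equation}

\noindent(ii) Let $u_k$ be smooth normalized solutions of heights $R_k\to\infty$, with $f_k\to1$ locally uniformly. Along a subsequence, $\mu_k\to\mu\in\cD_1$, and $u_k\to u$, $w_k\to w$ locally uniformly. Here $\det\nabla^2u=\mu$ in $\bR^3$, and $w$ is the transform of $u$. Moreover, $w$ has polynomial growth and satisfies \eqref{weak}.
\end{lemma}

\begin{proof}
Iterating \eqref{sec}, we find that $S_R\supset B_{cR^c}$ and
$$
c|X|^{1+c}-1\le u(X)\le N(1+|X|)^N\quad\text{in }S_R.
$$
So for $(t,y)\in E$ and $R$ large, the supremum defining $w$ is attained at an interior point of bounded size. This gives $E\subset\Psi(S_h)$. For $X,X'\in S_h$, \eqref{diam} applied in the domain $S_{2h}$ yields
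$$
c|X-X'|^{1/\beta}\le\big(\nabla u(X)-\nabla u(X')\big)\cdot(X-X')\le N|\Psi(X)-\Psi(X')|,
$$
which is \eqref{hold}. Assertion (ii) follows from the growth bounds, convexity, and the weak continuity of Monge--Amp\`ere measures.
\end{proof}

\begin{lemma}\label{pog}
Let $u$ be a smooth normalized layered solution of height $R$. For $1\le h\le R/4$ we have $D^2u\le N(h)I$ in $S_h$. Moreover,
$$
u(0,x)\ge c\,D^2u(0)x\cdot x\quad\text{if }(0,x)\in S_{R/4}.
$$
\end{lemma}

\begin{proof}
Let $e\in\bR^2$. The right-hand side is constant in the direction $(0,e)$. Hence Pogorelov's estimate (see \cite{Sa14} or \cite[Section 4.3]{Mo}), after a dilation in that direction, gives
$$
(h-u)u_{ee}\le N\sup_{S_h}u_e^2\quad\text{in }S_h,
$$
with an absolute constant $N$. Using it with $2h$ in place of $h$ proves the first assertion. For the second, take $e=x\ne0$ and $h=2u(0,x)$. By \eqref{sec}, $X\pm c(0,e)\in S_{2h}$ for every $X\in S_h$. Convexity gives $|u_e|\le Nh$ in $S_h$, so $u_{ee}(0)\le Nh$.
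\end{proof}

Let $\cN$ be the linear span of $1,t,y_1,y_2,ty_1,ty_2$, with $|\ell|$ denoting the largest absolute value of a coefficient of $\ell\in\cN$. Adding $\ell$ to $w$ does not affect \eqref{weq}. A \emph{model} is a function
\begin{equation}\label{model}
W(t,y)=\tfrac12Gy\cdot y-(\det G)P(t)+\ell(t,y),\qquad G>0,\quad\ell\in\cN.
\end{equation}
The models are exactly the transforms of the solutions in Theorem \ref{thm1}, with $G=A^{-1}$.

For $r>0$, define $\rho=\rho(r)$ by $\rho\,\mu((-\rho,\rho))=r^2$, and set $Q_r=(-\rho,\rho)\times B'_r$. The scaling
\begin{equation}\label{scal}
w(t,y)\mapsto r^{-2}w(\rho t,ry)
\end{equation}
preserves the form of \eqref{weq} and replaces $\mu$ by a measure in $\cD_1$. It maps $Q_{sr}$ to the new $Q_s$, and models to models with the same $G$. If $\mu\in\cD_1$, then $Q_1=(-1,1)\times B_1'$, and $\rho(r)\le r^2$ for $r\ge1$. For $r\le1$, \eqref{doub} gives
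\begin{equation}\label{kappa}
|Y|\le Nr^\kappa,\quad P(t)\le r^2\quad\text{in }Q_r,\qquad\kappa:=\frac2{1+\nu}.
\end{equation}

\subsection{Linear estimates}
Write $\cC_s(Y_0)=\{|t-t_0|<s,\ |y-y_0|<s\}$ and $\cC_s=\cC_s(0)$.

\begin{lemma}\label{lin}
Let $\mu\in\cD_1$, and let $a$ be a constant symmetric matrix with $C^{-1}I\le a\le CI$. Suppose that $z\in C((-1,1);L_2(B_1'))$, $|z|\le1$, and
$$
z_{tt}+(a:D^2z)\mu=0\quad\text{in }Q_1
$$
in the sense of distributions. Then $D^jz$ is continuous in $Q_1$ for each $j\ge0$, and $|D^jz|\le N(j,C)$ in $\cC_{1/2}$. Moreover, there are a symmetric matrix $\Gamma$ and $\ell\in\cN$, with $|\Gamma|+|\ell|\le N(C)$, such that in $\cC_{1/2}$
\begin{equation}\label{exp}
\big|z-\tfrac12\Gamma y\cdot y+(a:\Gamma)P-\ell\big|\le N(C)\,|Y|\big(|y|^2+P(t)\big).
\end{equation}
\end{lemma}

\begin{proof}
First mollify $z$ in $y$. We bound $Dz$ at an interior point $Y_0$. After an affine change of $y$, we may assume that $a=I$, $y_0=0$, and $z$ is defined near the closure of $\cC_s(Y_0)$. On $\cC_s(Y_0)\cap\{y_1>0\}$, consider
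$$
\zeta=\pm\big(z(t,y_1,y_2)-z(t,-y_1,y_2)\big)-\Lambda\big(P^{t_0}(t)+|y|^2+3y_1(s-y_1)\big).
$$
For $\Lambda=\Lambda(K,\nu,s)$ large, $\zeta\le0$ on the boundary. Also $\zeta_{tt}=(\Lambda-\Delta_y\zeta)\mu$. At an interior maximum point we would have $\Delta_y\zeta\le0$, so $\zeta$ would be strictly convex in $t$ nearby, which is impossible. Hence $\zeta\le0$ and $|z_1(Y_0)|\le2\Lambda s$. The same holds for $z_2$.

The $y$-derivatives solve the same equation, so all of them are locally bounded. By the equation they are also locally Lipschitz in $t$. These bounds do not depend on the mollification, which we now remove.

Write $z=\sum_{|\alpha|\le2}c_\alpha(t)y^\alpha+O(|y|^3)$ and $\Gamma=D^2z(0)$. Each $c_\alpha$ is bounded and $|c_\alpha''|\le N\mu$. For $|\alpha|=2$ this gives $c_\alpha=c_\alpha(0)+O(|t|)$. For $|\alpha|=1$, $c_\alpha$ differs from its tangent line at $0$ by $O(P)$. Finally, $c_0''=-(a:\Gamma+O(|t|))\mu$, so $c_0+(a:\Gamma)P$ differs from its tangent line by $O(|t|P)$. This proves \eqref{exp}.
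\end{proof}

The next lemma is a form of the Alexandrov--Bakelman--Pucci estimate.

\begin{lemma}\label{abp}
Let $m>0$ be smooth with $m\,dt\in\cD_1$. There is $\Lambda$, depending on $K$, $\nu$, $s$ and a bound for $|t_0|$, with the following property. Let $z\ge0$ be $C^2$ on the closure of $\cC_s(Y_0)$, with $z(Y_0)\le2$. Assume that for some $\Lambda'>0$, at every point,
\begin{equation}\label{impl}
z_{tt}\ge-\Lambda m,\ \ D^2z\ge-\Lambda I\quad\Longrightarrow\quad z_{tt}\le\Lambda'm,\ \ D^2z\le\Lambda'I.
\end{equation}
Then for $0<\delta\le1$,
$$
\int_{\cC_s(Y_0)\cap\{z\le z(Y_0)+\delta\}}m\,dt\,dy\ge c(s,\Lambda,\Lambda')\,\delta^3.
$$
\end{lemma}

\begin{proof}
Choose $\Lambda$ so that $q=\Lambda(P^{t_0}(t)+|y-y_0|^2/2)\ge4$ on $\partial\cC_s(Y_0)$. For $|\xi|\le\delta/(2s)$, the function $z+q-\xi\cdot(Y-Y_0)$ attains its minimum at an interior point. At this point $z\le z(Y_0)+\delta$, $\nabla(z+q)=\xi$ and $\nabla^2(z+q)\ge0$. By Hadamard's inequality and \eqref{impl}, we also have $\det\nabla^2(z+q)\le(\Lambda+\Lambda')^3m$ there. The area formula finishes the proof.
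\end{proof}

\section{Estimates near a model}\label{sec4}

In this section $w$ is a smooth solution of \eqref{weq} in $Q_1$, and $m\,dt\in\cD_1$. We fix $\sigma\in(0,\kappa)$ and $C\ge1$. Constants may depend on $K,\nu,\sigma,C$.

\begin{lemma}\label{step}
There are $\theta,\eps_0,\gamma_0\in(0,1)$ and $N$ with the following property. Let $W$ be a model \eqref{model} with $C^{-1}I\le G\le CI$. Suppose that $0<\eps\le\eps_0$ and
$$
|w-W|\le\eps,\qquad|F-1|\le\gamma_0\eps\quad\text{in }Q_1.
$$
Then there is a model $W'$ such that
$$
|G'-G|+|\ell'-\ell|\le N\eps,\qquad|w-W'|\le\eps\theta^{2+\sigma}\quad\text{in }Q_\theta.
$$
\end{lemma}

\begin{proof}
We may take $\ell=0$. Consider any sequence of such data with $\eps_k\to0$ and $\sup|F_k-1|/\eps_k\to0$, and put $z_k=(w_k-W_k)/\eps_k$. We may assume that $G_k\to G_\infty$ and $m_k\,dt\to\mu$. We claim that a subsequence of $z_k$ converges locally uniformly to a function $z_\infty$ as in Lemma \ref{lin}, with $a=\cof G_\infty$.

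The claim implies the lemma by contradiction. Indeed, take $\Gamma$ and $\ell_\infty$ from \eqref{exp}, and let $W'_k$ have the data $G_k+\eps_k\Gamma$ and $\eps_k\ell_\infty$. Since
$$
\det(G+\eps\Gamma)=\det G+\eps\cof G:\Gamma+\eps^2\det\Gamma,
$$
we get from \eqref{exp} and \eqref{kappa} that $|w_k-W_k'|\le\eps_k(N\theta^{2+\kappa}+o(1))$ in $Q_\theta$. It suffices to fix $\theta$ beforehand so small that $N\theta^\kappa\le\theta^\sigma/2$ and $Q_\theta\subset\cC_{1/2}$.

We prove the claim in two steps, omitting the index $k$ where possible.

{\em Convergence in $L_2$.} The functions $w(t,\cdot)$ are convex and uniformly bounded. Hence for $s<1$,
\begin{equation}\label{mass}
\sup_t\int_{B'_s}(\Delta_yw+\det D^2w)\,dy\le N(s).
\end{equation}
The matrix $\bar a=\frac12\cof(G+D^2w)$ is divergence free in $y$, satisfies $\bar a\ge cI$, and
$$
z_{tt}+m\,\partial_i(\bar a^{ij}z_j)=-m\,\frac{F-1}{\eps}\det D^2w.
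$$
Multiply by $\eta^2z$, where $\eta\in C_0^\infty(Q_1)$. Using $|z|\le1$, Cauchy's inequality and \eqref{mass}, we obtain
\begin{equation}\label{ener}
\int\eta^2\big(z_t^2+m|Dz|^2\big)\,dt\,dy\le N(\eta).
\end{equation}
Thus the $z_k$ are locally equicontinuous in $t$ with values in $L_2(B'_s)$. Moreover, every interval $J\Subset(-1,1)$ contains a point $t$ at which $\|Dz_k(t,\cdot)\|_{L_2(B_s')}\le N(J,s)$. By the Rellich and Arzel\`a--Ascoli theorems, a subsequence converges to some $z_\infty$ in $L_2(B_1')$, locally uniformly in $t$.

Now $\partial_i(\bar a^{ij}z_j)=\cof G:D^2z+\eps\det D^2z$. For a test function $\varphi$,
$$
\int\varphi\det D^2z\,dy=-\frac12\int\cof(D^2\varphi)Dz\cdot Dz\,dy.
$$
So by \eqref{ener} and \eqref{mass}, both the quadratic term and the right-hand side of the equation tend to zero as distributions. Therefore $z_\infty$ solves the linear equation, and it is continuous by Lemma \ref{lin}.

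{\em Uniform convergence.} For $2\times2$ matrices $0\le A_1\le A_2$ with $A_2\ge cI$, we have
$$
\det A_2-\det A_1=\tfrac12\cof(A_1+A_2):(A_2-A_1)\ge\tfrac c2\tr(A_2-A_1).
$$
Fix $\Lambda$. At a point where $\pm D^2z\ge-\Lambda I$, apply this to $D^2w$ and $G\mp\eps\Lambda I$. For large $k$, equation \eqref{weq} then gives
$$
\pm z_{tt}/m+c\tr(\Lambda I\pm D^2z)\le N(\Lambda).
$$
Hence both functions $1\pm z_k$ satisfy \eqref{impl}, with $\Lambda'$ independent of $k$.

Let $Y_k\to Y_0\in Q_1$. For small $s$ and $\delta$, Lemma \ref{abp} shows that $\pm z_k\le\pm z_k(Y_k)+\delta$ on a subset of $\cC_s(Y_k)$ whose $m_k\,dt\,dy$ measure is bounded below. On the other hand, $\int_{\cC_s(Y_k)}|z_k-z_\infty|^2m_k\,dt\,dy\to0$. Thus
$$
\inf_{\cC_{2s}(Y_0)}(\pm z_\infty)\le\liminf_k\big(\pm z_k(Y_k)\big)+\delta.
$$
Letting $s,\delta\to0$ gives $z_k(Y_k)\to z_\infty(Y_0)$, which proves the claim.
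\end{proof}

\begin{proposition}\label{epsreg}
There are $\eps_1,\gamma_1>0$ and $N$ with the following property. Let $W$ be a model with $C^{-1}I\le G\le CI$. Suppose that $0<\eps\le\eps_1$, $|w-W|\le\eps$ in $Q_1$, and
\begin{equation}\label{Fsmall}
|F-1|\le\gamma_1\eps r^\sigma\quad\text{in }Q_r,\quad0<r\le1.
\end{equation}

\noindent(i) We have $|D^2w(0)-G|\le N\eps$.

\noindent(ii) If $m\le C_1$ on $(-1,1)$, then $|Dw_t(0)-DW_t(0)|\le N(C_1)\eps$.

\noindent(iii) If $C_1^{-1}\le m\le C_1$ on $(-1,1)$, then there is a model $W_\infty$ such that $|w-W_\infty|\le N(C_1)\eps|Y|^{2+\sigma}$ in $Q_1$.
\end{proposition}

\begin{proof}
Use Lemma \ref{step} with $2C$ in place of $C$, and set $\gamma_1=\gamma_0$ and $r_j=\theta^j$. By induction and the scaling \eqref{scal}, we obtain models $W_j$, with $W_0=W$, such that
$$
|w-W_j|\le\eps r_j^{2+\sigma}\quad\text{in }Q_{r_j},\qquad|G_{j+1}-G_j|\le N\eps r_j^\sigma.
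$$
For small $\eps_1$ the matrices $G_j$ stay between $(2C)^{-1}I$ and $2CI$, so the induction continues. Since $w$ and $m$ are smooth and $m(0)>0$, Taylor's formula shows that $G_j\to D^2w(0)$ and $D\partial_tW_j\to Dw_t(0)$. This proves (i).

If $m\le C_1$, then $\rho(r)\ge c(C_1)r$. Undoing the scaling in the bound for $\ell'-\ell$ gives
$$
|D\partial_t(W_{j+1}-W_j)|\le N\eps r_j^\sigma,\qquad|W_{j+1}-W_j|\le N\eps r_j^\sigma(r_j+|Y|)^2\quad\text{in }Q_1.
$$
Summing the first inequality proves (ii). In case (iii), $|Y|$ is comparable to $r_i$ on $Q_{r_i}\setminus Q_{r_{i+1}}$. We take $W_\infty=\lim W_j$ and sum the second inequality over $j\ge i$.
\end{proof}

\begin{corollary}\label{conv}
Let $w_k$ be smooth solutions of \eqref{weq} with $F\equiv1$ on open sets exhausting $\bR^3$, and let $m_k\,dt\to\mu$ in $\cD_1$. If $w_k$ converges locally uniformly to a model for $\mu$ with matrix $G$, then $D^2w_k\to G$ locally uniformly.
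\end{corollary}

\begin{proof}
Replacing $P_\mu$ by $P_{\mu_k}$ changes the model by $o(1)$ on compact sets. Given a bounded sequence $Y_k$, translate $Y_k$ to the origin and apply \eqref{scal} with $r=1$. Proposition \ref{epsreg} (i) then gives $D^2w_k(Y_k)\to G$.
\end{proof}

\section{Estimates of tangential Hessians}\label{sec5}

We now remove the assumption that the solution is close to a model. All solutions in this section are smooth and layered. Put $U=\cof D^2w$ and
$$
\cL\varphi=\varphi_{tt}+mU^{ij}\varphi_{ij}=\varphi_{tt}+m\,\partial_i(U^{ij}\varphi_j),\qquad
\mathcal E(\varphi)=\varphi_t^2+mU^{ij}\varphi_i\varphi_j.
$$

\begin{lemma}\label{key}
Let $w$ solve \eqref{weq} with $F\equiv1$, and let $w_{11}<M$, where $M$ is a constant. Then $\phi=\log((M-w_{11})\Theta)$ satisfies
\begin{equation}\label{keyeq}
\cL\phi\le-\tfrac13\mathcal E(\phi).
\end{equation}
Equivalently, $\cL e^{\phi/3}\le0$.
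\end{lemma}

\begin{proof}
Write $H=D^2w$, $\psi=\log\Theta$, $g=w_{11}$ and $\chi=\log(M-g)$. Differentiating \eqref{weq} twice in $y$ gives
$$
\cL w_{ij}=-m\Theta\big(\psi_i\psi_j-\tr(H^{-1}H_iH^{-1}H_j)\big).
$$
On the other hand, since $\psi=\log\det H$,
$$
\cL\psi=(H^{-1})^{ij}\cL w_{ij}-\tr\big((H^{-1}H_t)^2\big)-mU^{ij}\tr(H^{-1}H_iH^{-1}H_j).
$$
As $U=\Theta H^{-1}$, the traces containing $H_i$ cancel. The matrix $H^{-1}H_t$ has two real eigenvalues with sum $\psi_t$. Hence
\begin{equation}\label{psi}
\cL\psi\le-mU^{ij}\psi_i\psi_j-\tfrac12\psi_t^2.
\end{equation}

Fix a point. The substitution $y_1\to y_1+\lambda y_2$ preserves the equation, $g$ and $\Theta$. So we may assume that $w_{12}=0$ at this point. There $U$ is diagonal, $U^{11}=w_{22}$, and $w_{122}=w_{22}(\psi_1-g_1/g)$. Because $H$ is a $2\times2$ matrix,
$$
\cL g=-2m\det H_1=-2m(g_1w_{122}-g_2^2)\ge-2mU^{11}g_1\psi_1.
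$$
Consequently,
$$
\cL\chi=-\frac{\cL g}{M-g}-\mathcal E(\chi)\le-2mU^{11}\chi_1\psi_1-\mathcal E(\chi).
$$
Adding \eqref{psi}, we get
$$
\cL\phi\le-mU^{11}(\chi_1+\psi_1)^2-mU^{22}(\chi_2^2+\psi_2^2)-\big(\chi_t^2+\tfrac12\psi_t^2\big).
$$
Since $\phi=\chi+\psi$ and $(p+q)^2\le3(p^2+q^2/2)$, this implies \eqref{keyeq}.
\end{proof}

\begin{lemma}\label{rigid}
Let $u_k$ be smooth normalized layered solutions of heights $R_k\to\infty$, and put $A_k=D^2u_k(0)$. Suppose that
$$
C^{-1}A_k\le D^2u_k\le CA_k\quad\text{in }S_1,
$$
with $C$ independent of $k$. Suppose also that there are $X_k\in\overline{S_{1/2}}$ and $e_k\in\bR^2\setminus\{0\}$ such that $g_k=(D^2u_k)^{-1}e_k\cdot e_k$ satisfies
\begin{equation}\label{almost}
\limsup_{k\to\infty}\ \sup_{S_h}\frac{g_k}{g_k(X_k)}\le1\quad\text{for every }h.
\end{equation}
Then, along a subsequence, $\sup_{S_1}|A_k^{-1/2}D^2u_k\,A_k^{-1/2}-I|\to0$.
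\end{lemma}

\begin{proof}
The constants in this proof are independent of $k$. The slice $S_1\cap\{t=0\}$ lies between two fixed discs, and on it $u_k$ is comparable to $A_kx\cdot x$. Hence $cI\le D^2u_k\le NI$ in $S_1$. After a rotation we may take $e_k=(1,0)$, so that $g_k=(\partial_{11}w_k)\circ\Psi_k$.

Pass to a subsequence as in Lemma \ref{comp} (ii), along which also $g_k(X_k)\to M>0$. By Lemma \ref{pog},
\begin{equation}\label{quad}
0\le w(0,y)\le N|y|^2,
\end{equation}
and on each compact set $E$ we have, for large $k$,
\begin{equation}\label{low}
D^2w_k\ge c(E)I.
\end{equation}
The points $Y_k=\Psi_k(X_k)$ are bounded. By \eqref{sec} and \eqref{hold}, there is a fixed $s>0$ such that $\cC_{2s}(Y_k)\subset\Psi_k(S_1)$.

{\em Step 1: $w_{11}\equiv M$.} Fix $\varrho$ so large that $\cC_{2s}(Y_k)\subset\cC_\varrho$. By \eqref{almost},
$$
M_k:=\sup_{\cC_{2\varrho}}\partial_{11}w_k+1/k\to M.
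$$
Let $\phi_k$ be the function in Lemma \ref{key} formed with $w_k$ and $M_k$. Then $\phi_k(Y_k)\to-\infty$.

Multiply \eqref{keyeq} by $\eta^2$, where $\eta\in C_0^\infty(\cC_{2\varrho})$ equals $1$ on $\cC_\varrho$, and integrate by parts. This gives
$$
\int\eta^2\mathcal E(\phi_k)\,dt\,dy\le36\int\mathcal E(\eta)\,dt\,dy\le N(\varrho).
$$
For the last bound we used $\tr U=\Delta_yw_k$, whose integral over each slice is bounded by convexity. In view of \eqref{low},
$$
\int_{\cC_\varrho}\big(|\partial_t\phi_k|^2+m_k|D\phi_k|^2\big)\,dt\,dy\le N(\varrho).
$$
Choose a slice on which $\|D\phi_k\|_{L_2(B'_\varrho)}\le N(\varrho)$, and let $c_k$ be the mean of $\phi_k$ on it. Poincar\'e's inequality and the bound for $\partial_t\phi_k$ yield
\begin{equation}\label{poin}
\sup_{|t|<\varrho}\|\phi_k(t,\cdot)-c_k\|_{L_2(B'_\varrho)}\le N(\varrho).
\end{equation}

In $\cC_{2s}(Y_k)$ we have $cI\le U\le NI$. Hence the supersolution $\exp((\phi_k-\phi_k(Y_k))/3)$ satisfies \eqref{impl} there. By Lemma \ref{abp}, $\phi_k\le\phi_k(Y_k)+3\log2$ on a set whose $m_k\,dt\,dy$ measure is bounded below. Together with \eqref{poin}, this forces $c_k\to-\infty$. Using \eqref{poin} again, and \eqref{low}, we see that
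$$
M_k-\partial_{11}w_k=e^{\phi_k}/\Theta_k\to0
$$
in Lebesgue measure on $\cC_\varrho$. These functions are bounded and $\varrho$ is arbitrary, so $w_{11}=M$ in $\bR^3$.

{\em Step 2: $w$ is a model.} By Step 1,
$$
w=\tfrac12My_1^2+y_1p(t,y_2)+v(t,y_2).
$$
Since $w$ is convex in $y_2$ for every $y_1\in\bR$, we have $p=p_0(t)+p_1(t)y_2$. Thus \eqref{weak} becomes
\begin{equation}\label{red}
w_{tt}+\big(Mw_{22}-p_1(t)^2\big)\mu=0.
\end{equation}
For $\xi\in\bR^2$, the function $z=w(t,y+\xi)-w(t,y)$ has $z_{11}=0$. It therefore solves $z_{tt}+M(\Delta_yz)\mu=0$. By Lemma \ref{lin} and \eqref{scal},
$$
|D^jz(Y)|\le N(j)R^{-j}\sup_{Q_R}|z|
$$
for every $Y$ and all large $R$. Since $w$ has polynomial growth, $D^jz\equiv0$ for some $j$ independent of $\xi$. So $w(t,\cdot)$ is a polynomial of degree at most $j$.

Let $n\ge2$ be the largest degree that occurs, and let $w^{(n)}$ be the homogeneous part of that degree. By \eqref{red}, $w^{(n)}$ is affine in $t$. It is convex in $y$, being the limit of $R^{-n}w(t,Ry)$. Its Hessian in $y$ is thus nonnegative and affine in $t\in\bR$, hence independent of $t$. Therefore $w^{(n)}$ is independent of $t$, and \eqref{quad} gives $n=2$. Now \eqref{red} and \eqref{low} show that $w$ has the form \eqref{model}.

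The sets $\Psi_k(S_1)$ are uniformly bounded, so Corollary \ref{conv} completes the proof.
\end{proof}

\begin{theorem}\label{apriori}
Let $\Omega$ and $\mu$ be as in Theorem \ref{thm2}, and let $u$ be a smooth solution of \eqref{dir} with $f\equiv1$. Then $N^{-1}I\le D^2u\le NI$ in $\Omega_d$, where $N=N(K,\nu,d)$. Moreover, $D^2u$ has a modulus of continuity in $\Omega_d$ that depends only on $K$, $\nu$ and $d$.
\end{theorem}

\begin{proof}
Take $h_0$ from Lemma \ref{caf} (ii) for $\Omega_{d/2}$. The upper bound follows from Lemma \ref{pog} after normalizing $S_{h_0/4}(X)$. Below we use that \eqref{norm} turns a function $(D^2u)^{-1}e\cdot e$ into one of the same form.

{\em The lower bound.} Suppose that it fails along a sequence $u_k$. Let $\delta_k(X)$ be the distance from $X$ to the boundary of the $k$th domain, minus $d/2$. Choose $X_k$ maximizing
$$
\delta_k^{1/\beta}\,|(D^2u_k)^{-1}|
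$$
over the points of the domain where $\delta_k\ge0$. The maxima tend to infinity. Put $A_k=D^2u_k(X_k)$ and $\lambda_k=|A_k^{-1}|$. Let $e_k$ be a unit eigenvector of $A_k^{-1}$ with eigenvalue $\lambda_k$.

Suppose that $h\le h_0$ and
\begin{equation}\label{scale}
|A_k^{-1/2}D^2u_k\,A_k^{-1/2}-I|\le\tfrac12\quad\text{in }S_h(X_k).
\end{equation}
Then $S_h(X_k)$ contains a segment of length $(h\lambda_k)^{1/2}$ in the direction $(0,e_k)$, so $h\le N/\lambda_k$. Hence for large $k$ there is a largest $h=h_k\in(0,h_0)$ satisfying \eqref{scale}, and $h_k\le N/\lambda_k$. By maximality, the supremum over $S_{h_k}(X_k)$ of the left-hand side of \eqref{scale} equals $1/2$.

For fixed $R$, \eqref{diam} shows that the diameter of $S_{Rh_k}(X_k)$ is at most $N(R/\lambda_k)^\beta=o(\delta_k(X_k))$. By the choice of $X_k$, in this section
$$
(D^2u_k)^{-1}e_k\cdot e_k\le|(D^2u_k)^{-1}|\le(1+o(1))\lambda_k.
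$$
Normalize $S_{h_k}(X_k)$. The resulting solutions have heights $h_0/h_k\to\infty$. They satisfy the hypotheses of Lemma \ref{rigid}, with the origin as the distinguished point. The conclusion of that lemma contradicts the choice of $h_k$.

{\em The modulus of continuity.} Suppose that $X_k,X_k'\in\Omega_d$ and $|X_k-X_k'|\to0$, while $|D^2u_k(X_k)-D^2u_k(X_k')|$ stays away from zero. By \eqref{diam}, $X_k'\in S_{\eta_k}(X_k)$ with $\eta_k\to0$. Choose integers $J_k\to\infty$ such that $J_k^{J_k}\eta_k\to0$.

By the bounds just proved, the first diagonal entry $g_k$ of $(D^2u_k)^{-1}$ lies in $[N^{-1},N]$ in $\Omega_{d/2}$. So one of the heights $h_k=J_k^j\eta_k$, $0\le j<J_k$, satisfies
$$
\sup_{S_{J_kh_k}(X_k)}g_k\le N^{2/J_k}\sup_{S_{h_k}(X_k)}g_k.
$$
Normalize $S_{2h_k}(X_k)$. Lemma \ref{rigid} applies, the distinguished point being a maximum point of $g_k$ on the closure of $S_{h_k}(X_k)$. It gives $D^2u_k(X_k')-D^2u_k(X_k)\to0$ along a subsequence, a contradiction.
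\end{proof}

\begin{remark}
With three or more tangential variables, at a critical point of $w_{11}$ where $D^2w=I$, one has
$$
\cL w_{11}=-2m\sum_{2\le i<j}(w_{1ii}w_{1jj}-w_{1ij}^2).
$$
This has no sign, which is why our results are confined to $\bR^3$.
\end{remark}

\section{Proof of Theorem \ref{thm1}}\label{sec6}

By Lemma \ref{caf}, $u$ is $C^1$ and has bounded sections. Normalize $S_h(0)$ by a map $T_h$, and call the resulting function $u_h$. Then $u_h-1$ solves a problem \eqref{dir} with $f\equiv1$ and constants independent of $h$. We approximate it by smooth solutions and apply Theorem \ref{apriori}. In a fixed ball about the origin, $D^2u_h$ is continuous and
$$
N^{-1}I\le D^2u_h\le NI,\qquad|D^2u_h(X)-D^2u_h(0)|\le\omega(|X|),
$$
where $\omega(0+)=0$, and $N$ and $\omega$ do not depend on $h$.

In particular, $A=D^2u(0)$ is positive definite. The sections exhaust $\bR^3$, so $T_h^{-1}X\to0$ for each fixed $X$. Returning to $u$, we obtain
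$$
|A^{-1/2}D^2u(X)A^{-1/2}-I|\le N\omega(|T_h^{-1}X|)\to0\quad\text{as }h\to\infty.
$$
Thus $D^2u\equiv A$, and
$$
w(t,y)=\tfrac12A^{-1}y\cdot y+p(t)\cdot y+q(t).
$$

Any compact set of points $(t,y)$ has its preimage under $\Psi$ compactly contained in some $S_h(0)$. On such a set, $w$ is the uniform limit of the transforms of the smooth approximations in $S_h(0)$. Hence $w$ satisfies \eqref{weak}, which gives $p''=0$ and $q''=-\mu/\det A$. So $w$ is a model, and $u$ has the form \eqref{sol} up to an affine function. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec7}

Mollify $f\,d\mu\,dx$ by a product kernel. The result has the form $f^\eps m^\eps\,dt\,dx$, where $m^\eps$ is the mollification of $\mu$. The function $f^\eps(t,\cdot)$ is an average of translates of the functions $f(t',\cdot)$, so it still satisfies Assumption \ref{ass1}. It is therefore enough to prove the estimates for smooth solutions. Constants below depend on $K,\nu,\sigma,d$.

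Fix $X_0=(t_0,x_0)\in\Omega_d$. We freeze only the tangential variables, and write
$$
f\mu=\frac{f(t,x)}{f(t,x_0)}\,\mu_0,\qquad d\mu_0=f(t,x_0)\,d\mu,\qquad\mu_0\in\cD(K^3,\nu).
$$
Normalize $S_h(X_0)$ with respect to this factorization, and mark the new objects by a tilde. By \eqref{diam}, $|TX|\le Nh^\beta|X|$, and so
\begin{equation}\label{frozen}
|\tilde f(X)-1|\le Nh^{\beta\sigma}|X|^\sigma.
\end{equation}

\begin{lemma}\label{start}
There is $C$ such that, for every $\eps>0$ and all $h\le h(K,\nu,\sigma,d,\eps)$, the following holds. The function $\tilde w$ solves \eqref{weq} in $Q_1$, and $|\tilde w-W|\le\eps$ there for some model $W$ with $C^{-1}I\le G\le CI$ and $|\ell|\le C$.
\end{lemma}

\begin{proof}
Take any sequence of solutions, points and heights $h_k\to0$. By \eqref{frozen} and Lemma \ref{comp}, a subsequence of $\tilde u_k$ converges to an entire layered solution. The limit is nonnegative and vanishes at the origin. By Theorem \ref{thm1}, it has the form \eqref{sol}. Its section of height $1$ lies between two fixed balls, which bounds $A$, $A^{-1}$ and $b$. Since $\tilde w_k$ and $P_{\tilde\mu_k}$ converge uniformly on $Q_1$, the lemma follows by contradiction.
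\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) By \eqref{frozen}, \eqref{hold} and \eqref{kappa},
$$
|\tilde F-1|\le Nh^{\beta\sigma}r^{\sigma_1}\quad\text{in }Q_r,\qquad\sigma_1=\kappa\beta\sigma<\kappa.
$$
We use Proposition \ref{epsreg} with the exponent $\sigma_1$. Choose $\eps\le\eps_1$ so that its constant satisfies $N\eps\le1/(2C)$. Then fix $h$ so small that Lemma \ref{start} and \eqref{Fsmall} hold. We obtain $cI\le D^2\tilde w(0)\le NI$. Since $h$ is now a controlled constant, $T$ and $T^{-1}$ are bounded by \eqref{diam}. Assertion (i) follows from \eqref{leg}.

(ii) For the $h$ just fixed, $\tilde m\le N$ on $(-1,1)$. Proposition \ref{epsreg} (ii) gives $|D\tilde w_t(0)|\le N$. By \eqref{leg} and (i), $|Du_t(X_0)|\le N$. Finally, the equation gives
$$
u_{tt}=\frac{fm}{\det D^2u}+(D^2u)^{-1}Du_t\cdot Du_t\le N.
$$

(iii) We may take $\nu=\kappa=1$. By (ii) and the equation, $cI\le\nabla^2u\le NI$ in $\Omega_{d/2}$. Hence small sections are comparable to balls of radius $\sqrt h$. It follows that $cI\le\nabla^2\tilde u\le NI$ on any fixed ball, uniformly for small $h$. Therefore $|\tilde\Psi^{-1}(Y)|\le N|Y|$ in $Q_1$, and \eqref{frozen} gives
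$$
|\tilde F-1|\le Nh^{\beta\sigma}r^\sigma\quad\text{in }Q_r.
$$
Choose $\eps$ and $h$ again, and apply Proposition \ref{epsreg} (iii) with the exponent $\sigma$. In the original variables, for every $Y_0\in\Psi(\Omega_d)$,
$$
|w(Y)-\pi_{Y_0}(Y)-q_{Y_0}(t)|\le N|Y-Y_0|^{2+\sigma}\quad\text{for }|Y-Y_0|\le c.
$$
Here $q_{Y_0}$ depends only on $t$, and $\pi_{Y_0}$ is a quadratic polynomial with $D\nabla\pi_{Y_0}=D\nabla w(Y_0)$.

Let $Y_1\in\Psi(\Omega_d)$ and $s=|Y_1-Y_0|\le c/2$. Put $\pi=\pi_{Y_0}-\pi_{Y_1}$. Subtracting the values at $y=y_0$ removes the functions of $t$, so
$$
|\pi(t,y)-\pi(t,y_0)|\le Ns^{2+\sigma}\quad\text{in }B_s(Y_0).
$$
Thus $|D\nabla w(Y_0)-D\nabla w(Y_1)|\le Ns^\sigma$. Since $\Psi$ is Lipschitz in $\Omega_d$, \eqref{leg} gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{ot}]
By \cite{C92}, the map is $\nabla u$, where $u$ is a strictly convex Alexandrov solution of $\det\nabla^2u=f/g(\nabla u)$ with locally H\"older continuous gradient. On a small closed cylinder in $\Omega$, the right-hand side satisfies Assumption \ref{ass1} with some $K$ and $\sigma$. Extend it to $\bR^3$ by composing with the nearest point projection onto the cylinder. Theorem \ref{thm2} (ii), applied in a section contained in the cylinder, bounds $\nabla^2u$ from above. The equation then bounds it from below.
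\end{proof}

\section{Variably partially BMO right-hand sides}\label{sec8}

We now apply Theorem \ref{thm2} to data that are only close to layered ones on average. The following is an affine version of the condition in \cite{Kr,DK}, with ellipsoids in place of balls.

\begin{assumption}[$\gamma$]\label{ass2}
We have $K^{-1}\le f\le K$. There is $R_0>0$ such that, for every ellipsoid $E\subset\Omega$ of diameter at most $R_0$,
$$
\int_E|f(X)-\bar f(\xi\cdot X)|\,dX\le\gamma|E|
$$
for some unit vector $\xi$ and some Borel function $\bar f:\bR\to[K^{-1},K]$, both depending on $E$.
\end{assumption}

For example, a function between $K^{-1}$ and $K$ satisfies this for every $\gamma>0$ if it has a modulus of continuity in $x$ that is independent of $t$.

\begin{theorem}\label{thm3}
For every $p\in(1,\infty)$ there is $\gamma=\gamma(K,p)\in(0,1)$ with the following property. Let $\Omega$ be open and convex, with $B_{1/K}\subset\Omega\subset B_K$. Let $u\in C(\overline\Omega)$ be the convex solution of $\det\nabla^2u=f$ with $u=0$ on $\partial\Omega$. Under Assumption \ref{ass2} $(\gamma)$,
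$$
\|u\|_{W^{2,p}(\Omega_d)}\le N(K,p,R_0,d).
$$
\end{theorem}

In this section, $N$, $N_1$, $N_2$ and $c$ depend only on $K$, while $N'$ and $h_1$ also depend on $R_0$ and $d$. We use two known facts. First, $\|u\|_{W^{2,1}(\Omega_{d/4})}\le N'$ by \cite{DF}. Second, the following Vitali lemma holds with some $\theta=\theta(K)\in(0,1)$; see \cite{DFS,Fi}. If each point $X$ of a compact subset of $\Omega_{d/2}$ is assigned a height $h(X)\le h_1$, then the set is covered by finitely many of the sections $S_{h(X)}(X)$, chosen so that the corresponding sections $S_{\theta h(X)}(X)$ are disjoint.

Let $r(X,h)$ be the radius of the largest ball centered at $X$ and contained in $S_h(X)$. Put $a(X,h)=h/r(X,h)^2$.

\begin{lemma}\label{dens}
Under Assumption \ref{ass2} $(\gamma)$, there are $N_1\ge2$ and $h_1$ such that, for $X\in\Omega_{d/2}$, $h\le h_1$ and $a=a(X,h)$,
\begin{gather}
\int_{S_h(X)\cap\{|\nabla^2u|>N_1a\}}|\nabla^2u|\le N\gamma^{1/3}a\,|S_h(X)|,\label{d1}\\
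|S_h(X)|\le N\big|S_{\theta h}(X)\cap\{|\nabla^2u|>a/N_1\}\big|.\label{d2}
\end{gather}
\end{lemma}

\begin{proof}
For small $h_1$, the section $S_{2h}(X)$ lies in an ellipsoid of comparable volume to which Assumption \ref{ass2} applies. Rotate so that $\xi$ is the $t$-direction, and normalize $S_h(X)$. Then
\begin{equation}\label{back}
c\,a\,\lambda_{\min}(\nabla^2\tilde u)\le|\nabla^2u|\le Na\,|\nabla^2\tilde u|.
\end{equation}
We keep the letters $f$ and $\bar f$ for the transformed densities. They lie between $c$ and $N$, and $\int_{S_2}|f-\bar f|\le N\gamma$.

By convexity, $\int_{S_1}\Delta\tilde u\le N$. So $|\nabla^2\tilde u|\le N$ on at least half of $S_\theta$, and there $\nabla^2\tilde u\ge cI$ by the equation. With \eqref{back}, this proves \eqref{d2}.

Let $v$ solve $\det\nabla^2v=\bar f(t)$ in $S_2$, with $v=2$ on $\partial S_2$. Theorem \ref{thm2} (ii) and the equation give $cI\le\nabla^2v\le NI$ in $S_{3/2}$. Let $\zeta$ solve $\det\nabla^2\zeta=|f-\bar f|$ in $S_2$, with zero boundary values. The comparison principle gives $v+\zeta\le\tilde u$ and $\tilde u+\zeta\le v$. Hence $|\tilde u-v|\le N\gamma^{1/3}$, by Alexandrov's estimate.

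Let $s_1,s_2,s_3$ be the eigenvalues of $(\nabla^2v)^{-1}\nabla^2\tilde u$. Take a nonnegative cutoff $\eta\in C_0^\infty(S_{3/2})$ that equals $1$ on $S_1$. Since $\cof\nabla^2v$ is bounded and divergence free,
$$
\int\eta\bar f\sum_i(s_i-1)=\int(\tilde u-v)\cof\nabla^2v:\nabla^2\eta\le N\gamma^{1/3}.
$$
Also $\sum_i\log s_i=\log(f/\bar f)$ almost everywhere. Therefore
$$
\int_{S_1}\sum_i(s_i-1-\log s_i)\le N\gamma^{1/3}.
$$
Each summand is nonnegative, and is at least $s_i/10$ when $s_i\ge2$. With \eqref{back}, this proves \eqref{d1} for large $N_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The function $a(X,h)$ is continuous in $h$. At a point of twice differentiability, it tends to $|\nabla^2u(X)|/2$ as $h\to0$. By \eqref{diam}, $a(X,h)\le N'/h$. Consequently $S_h(X)$ has diameter less than $N'a(X,h)^{-\beta}$.

With this last constant $N'$, put $a_j=N_1^{2j}$, and let $\Omega^j$ be the neighborhood of $\Omega_d$ of radius $N'\sum_{i>j}a_i^{-\beta}$. Set
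$$
E_j=\{X\in\Omega^j:|\nabla^2u(X)|>N_1a_j\}.
$$
Choose $j_0=j_0(K,R_0,d)$ so that $\Omega^{j_0}\subset\Omega_{d/2}$ and $a(\cdot,h_1)<a_{j_0}$ in $\Omega_{d/2}$.

Let $j>j_0$. For almost every $X\in E_j$ there is $h(X)\le h_1$ with $a(X,h(X))=a_j$, and then $S_{h(X)}(X)\subset\Omega^{j-1}$. Apply the Vitali lemma to compact sets of such points. Since $a_j/N_1=N_1a_{j-1}$, the bounds \eqref{d1} and \eqref{d2} give
$$
\int_{E_j}|\nabla^2u|\le N\gamma^{1/3}a_j|E_{j-1}|\le N_2\gamma^{1/3}\int_{E_{j-1}}|\nabla^2u|.
$$
Choose $\gamma$ so that $N_2\gamma^{1/3}N_1^{2(p-1)}\le1/2$. Then
$$
\int_{\Omega_d}|\nabla^2u|^p\le(N_1a_{j_0})^p|\Omega|+\sum_{j\ge j_0}(N_1a_{j+1})^{p-1}\int_{E_j}|\nabla^2u|.
$$
Each term of the series is at most half of the preceding one, and the first is controlled by the $W^{2,1}$ estimate. This proves the theorem.
\end{proof}

\end{document}
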